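# Lamplighter chains: a cutoff criterion for every base graph, and the limit profile on thin tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dembo, Ding, Miller and Peres proved that the lamplighter chain on $\mathbb Z_n^2\times\mathbb Z_{\lfloor a\log n\rfloor}$ has cutoff, and found its mixing time to first order. We strengthen this in two ways. First, on every base graph the mixing window is $O(\sqrt{t_{\rm hit}t_{\rm cov}})$. Hence cutoff holds if and only if $t_{\rm hit}=o(t_{\rm cov})$. Second, for every $a$ above their phase transition we find the second-order term, the exact order of the window, and the limit profile. The profile is the total variation distance between white noise and white noise shifted by a Gaussian multiplicative chaos. The same proof gives a Gaussian profile on $\mathbb Z_n^d$, $d\ge3$.

## 1. Introduction

Let $P$ be an irreducible reversible Markov kernel on a finite set $V$, with $|V|\ge2$ and $P(x,x)\ge1/2$. On a graph, $P$ is lazy simple random walk. Write $t_{\rm hit}$ and $t_{\rm cov}$ for the maximal expected hitting and cover times.

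The *lamplighter chain* has states $(\sigma,x)\in\{\pm1\}^V\times V$. In one step it moves from $x$ to $y\sim P(x,\cdot)$ and resamples $\sigma_x,\sigma_y$ uniformly. Let $d^\diamond(t)$ be its worst-case total variation distance from equilibrium, and let $t^\diamond_{\rm mix}(\varepsilon)=\min\{t:d^\diamond(t)\le\varepsilon\}$.

In [DDMP] lamps are not resampled at holding steps. On a graph this changes $d^\diamond(t)$ by at most $2^{-t}$, so our asymptotic statements hold for either convention.

### Previous results

Häggström and Jonasson [HJ] treated complete graphs and cycles. Peres and Revelle [PR] proved cutoff at $t_{\rm cov}$ on $\mathbb Z_n^2$. For transitive graphs with $t_{\rm hit}=o(t_{\rm cov})$ they located the mixing time within a factor $2+o(1)$. Miller and Peres [MP] proved cutoff at $t_{\rm cov}/2$ for a class of locally transient graphs that includes $\mathbb Z_n^d$, $d\ge3$. Dembo, Kumagai and Nakamura [DKN] treated fractal graphs of spectral dimension different from $2$.

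For $\mathbb Z_n^2\times\mathbb Z_{\lfloor a\log n\rfloor}$, the main theorem of Dembo, Ding, Miller and Peres [DDMP], written in steps of the lazy walk, is
$$t^\diamond_{\rm mix}(\varepsilon)\sim\frac{12}{\pi}\Psi(\phi)\,n^2\log^2n,\qquad 
\Psi(\phi)=\begin{cases}\big(1+(1-2^{-1/2})\phi\big)^2,&\phi\le1+\sqrt2,\\ \phi+\frac12,&\phi>1+\sqrt2.\end{cases}$$
Here $\phi=\pi R_3a$, and $R_d$ is the effective resistance from $0$ to $\infty$ in $\mathbb Z^d$.

To my knowledge these first-order results remain the best available. General cutoff criteria are now known under non-negative curvature [S] and on abelian and nilpotent groups [BHS, HHS]. They do not cover lamplighter chains over general graphs. The description of late points in [PRS] concerns times $\alpha t_{\rm cov}$ with $\alpha>1/2$, which lie beyond the mixing window.

### New results

**Theorem 1.** There is a universal constant $C$ such that for every $P$ as above and every $\varepsilon\in(0,1/2)$,
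$$t^\diamond_{\rm mix}(\varepsilon)-t^\diamond_{\rm mix}(1-\varepsilon)\le C\varepsilon^{-1/2}\sqrt{t_{\rm hit}\,t_{\rm cov}}.$$
For any sequence of connected graphs with $|V|\to\infty$, the lamplighter chains have cutoff if and only if $t_{\rm hit}=o(t_{\rm cov})$.

For the second result, fix $d\ge3$ and let
$$V=\mathbb Z_n^2\times\mathbb Z_h^{d-2},\qquad 3\le h=h_n\le n,\qquad m=h^{d-2},\qquad N=n^2m.$$
Assume $m/\log n\to a\in(0,\infty]$, and put
$$\phi=\pi R_da,\qquad \gamma=\sqrt{2/(1+2\phi)}.$$
Then $\phi>1+\sqrt2$ exactly when $\gamma<2-\sqrt2$. Let $t_*$ be the expected time for the lazy walk to hit $0$ from a uniform start.

On $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, let $\Phi$ be the zero-average Gaussian free field with covariance
$$\Gamma(z)=\sum_{k\in\mathbb Z^2\setminus\{0\}}\frac{e^{2\pi ik\cdot z}}{2\pi|k|^2}=\log\frac1{|z|}+O(1).$$
Let $F_j$ be the Fejér kernels and $\Phi_j=\Phi*F_j$. The Gaussian multiplicative chaos [K, B] is the $L^2$ limit
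$$M_\gamma(Q)=\lim_{j\to\infty}\int_Q\exp\Big(\gamma\Phi_j(z)-\tfrac{\gamma^2}2\mathbb E\Phi_j(z)^2\Big)dz.$$
Its total mass is almost surely positive. Let $\xi$ be an independent white noise. We regard $\xi$ and $M_\gamma$ as processes indexed by the half-open dyadic squares $Q$, and set
$$D_\gamma(s)=\big\|\mathrm{Law}(\xi+e^{-s}M_\gamma)-\mathrm{Law}(\xi)\big\|_{\rm TV}.$$

**Theorem 2.** Suppose $1+\sqrt2<\phi\le\infty$. For every $s\in\mathbb R$,
$$d^\diamond\Big(\big\lfloor t_*\big(\tfrac12\log N+s\big)\big\rfloor\Big)\longrightarrow D_\gamma(s).$$
The function $D_\gamma$ is continuous and nonincreasing, with limits $1$ at $-\infty$ and $0$ at $+\infty$. Moreover,
$$t_*=4dn^2\Big(R_dm+\frac1{2\pi}\log\frac nh+O(1)\Big).$$

When $a=\infty$, in particular on $\mathbb Z_n^d$, we have $\gamma=0$. Then $M_0$ is Lebesgue measure and $D_0(s)=\operatorname{erf}(e^{-s}/\sqrt8)$.

**Corollary 3.** Consider $\mathbb Z_n^2\times\mathbb Z_{\lfloor a\log n\rfloor}$ and fix $\varepsilon\in(0,1/2)$. For every $a>0$, the window $t^\diamond_{\rm mix}(\varepsilon)-t^\diamond_{\rm mix}(1-\varepsilon)$ is $O(n^2\log^{3/2}n)$. If $\phi>1+\sqrt2$, it has order exactly $n^2\log n$, and
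$$t^\diamond_{\rm mix}(\varepsilon)=\frac6\pi n^2\log n\,\Big[(1+2\phi)\log n+\big(\phi-\tfrac12\big)\log\log n+O(1)\Big].$$

For $\phi\le1+\sqrt2$ we prove only the window bound, and do not determine the second-order term or the profile. No result of [DDMP] is used in the proofs.

## 2. Proof of Theorem 1

### 2.1 Planted sets

Let $\mu$ be uniform on $\{\pm1\}^V$. For $A\subset V$, let $\mu_A$ be $\mu$ conditioned on $\sigma\equiv1$ on $A$. For a random set $U$, the mixture $\mathbb E\mu_U$ has $\mu$-density
$$L_U(\sigma)=\mathbb E\prod_{x\in U}(1+\sigma_x)=\sum_{S\subset V}\mathbb P(S\subset U)\,\sigma_S,\qquad \sigma_S=\prod_{x\in S}\sigma_x. \tag{1}$$
This is an increasing function of $\sigma$. Put $\Delta(U)=\|\mathbb E\mu_U-\mu\|_{\rm TV}$.

In this section $\pi$ is the stationary law of $P$. For a random vertex $Y$, put
$$\Delta(U;Y)=\|\mathbb E[\mu_U\otimes\delta_Y]-\mu\otimes\pi\|_{\rm TV}.$$
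Then $\Delta(U)\le\Delta(U;Y)$, with equality if $Y\sim\pi$ is independent of $U$. Both quantities are $1$-Lipschitz in the law of $(U,Y)$ for total variation.

By symmetry we may start all lamps at $+1$. Let $U_t=V\setminus\{X_0,\dots,X_t\}$, where $X$ is the base chain. For $t\ge1$, the distance from equilibrium at time $t$ is $\Delta(U_t;X_t)$.

**Lemma 4.** If $U\subset U'$ almost surely, then $\Delta(U;Y)\le\Delta(U';Y)$ and $\Delta(U)\le\Delta(U')$.

*Proof.* The distance $\Delta(U;Y)$ is attained by the event on which $\mathbb E[\mu_U\otimes\delta_Y]$ exceeds $\mu\otimes\pi$. As in (1), its section at each vertex is an increasing subset of $\{\pm1\}^V$. The $\mu_A$-measure of an increasing set increases with $A$, which gives the first claim. An independent $Y\sim\pi$ gives the second. ∎

**Lemma 5.** Let $W$ be a random set with $\mathbb P(x\in W)\le\delta$ for all $x$. Let $\mathsf K$ be the kernel that samples $W$ and resamples the lamps outside $W$. If $\nu$ is a probability measure with $\nu\le C_0\mu_A$, then
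$$\|\nu\mathsf K-\mu_A\mathsf K\|_{\rm TV}\le\tfrac12\sqrt{C_0\delta}.$$

*Proof.* Write $d\nu/d\mu_A=\sum_{S\subset V\setminus A}c_S\sigma_S$. Then $c_\emptyset=1$ and $\sum c_S^2\le C_0$. Given $W$, resampling sends $\mu_A$ to $\mu_{A\cap W}$. It sends $\nu$ to the measure with $\mu_{A\cap W}$-density $\sum_{S\subset W\setminus A}c_S\sigma_S$. By convexity and Cauchy–Schwarz, twice the distance is at most $\big(\sum_{S\ne\emptyset}c_S^2\,\mathbb P(S\subset W)\big)^{1/2}$. ∎

### 2.2 Monotone properties of the unvisited set

The next lemma follows the idea of Aldous's concentration results for cover times and increasing set-valued processes [A1, A2]. Write $H=t_{\rm hit}$.

**Lemma 6.** Let $\mathcal A$ be a nonempty family of subsets of $V$, closed under taking subsets. Let $T=\min\{k:U_k\in\mathcal A\}$. From any starting vertex,
$$\operatorname{Var}T\le8H\,\mathbb ET\le8Ht_{\rm cov}.$$

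*Proof.* Define
$$F(x,A)=\mathbb E_x\min\{k:A\setminus\{X_0,\dots,X_k\}\in\mathcal A\}.$$
This increases with $A$, and $F(x,A)=F(x,A\setminus\{x\})$. Waiting until the chain hits $y$ shows that $F(x,A)\le H+F(y,A)$. Therefore $Y_k=F(X_k,U_k)$ satisfies
$$Y_k\le Y_j+H\quad(j\le k),\qquad Y_{k+1}\ge Y_k-H. \tag{2}$$
Also $Y_k+k\wedge T=\mathbb E[T\mid\mathcal F_k]$ is a martingale for the natural filtration.

Put $T_0=0$ and $T_{i+1}=T\wedge\min\{k>T_i:Y_k\le Y_{T_i}-H\}$. Then $T_i=T$ once $i\ge Y_0/H$. Let $D_i=T_{i+1}-T_i$ and $J_i=Y_{T_i}-Y_{T_{i+1}}$. By (2), $0\le J_i\le2H$.

On $\{T_i\le k<T_{i+1}\}$, optional stopping and (2) give
$$\mathbb E[T_{i+1}-k\mid\mathcal F_k]=Y_k-\mathbb E[Y_{T_{i+1}}\mid\mathcal F_k]\le3H.$$
Since $D_i^2\le2\sum_{T_i\le k<T_{i+1}}(T_{i+1}-k)$, we get $\mathbb ED_i^2\le6H\,\mathbb ED_i$. The variables $D_i-J_i$ are martingale increments with sum $T-\mathbb ET$. Hence
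$$\operatorname{Var}T\le\sum_i\mathbb E(D_i^2+J_i^2)\le6H\,\mathbb ET+2HY_0=8H\,\mathbb ET.\qquad∎$$

### 2.3 The window bound

Fix the starting vertex. Put
$$t=1\vee t^\diamond_{\rm mix}(1-\varepsilon),\qquad t'=t+\big\lceil4\sqrt{8Ht_{\rm cov}/\varepsilon}\,\big\rceil.$$
Using the density at the *later* time $t'$, define
$$B=\{\sigma:L_{U_{t'}}(\sigma)\le2/\varepsilon\},\qquad\mathcal A=\{A:\mu_A(B)\ge\varepsilon/4\}.$$
The set $B$ is decreasing, so $\mathcal A$ is closed under subsets. Markov's inequality gives $\mu(B)\ge1-\varepsilon/2$. Since $\Delta(U_t)\le1-\varepsilon$, we get $\mathbb E\mu_{U_t}(B)\ge\varepsilon/2$. Thus $\mathbb P(U_t\in\mathcal A)\ge\varepsilon/4$.

By Lemma 6 and Chebyshev's inequality, $\mathbb ET\le t+2\sqrt{8Ht_{\rm cov}/\varepsilon}$. A second application gives
$$\mathbb P(U_{t'}\notin\mathcal A)\le\varepsilon/4.$$
Let $A$ have the law of $U_{t'}$ conditioned to lie in $\mathcal A$, and let $\nu_A=\mu_A(\cdot\mid B)$. Then
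$$\nu_A\le\frac4\varepsilon\mu_A,\qquad \mathbb E\nu_A\le\frac8\varepsilon\mathbf 1_B\,\mathbb E\mu_{U_{t'}}\le\frac{16}{\varepsilon^2}\mu. \tag{3}$$

Let $\delta=(\varepsilon^2/12)^2$. A lazy reversible chain has $1/4$-mixing time at most $2H+1$ [LPW, Chapter 10]. Also, any vertex is hit within $\lceil2H\rceil$ steps with probability at least $1/2$. So there is $r=O(H\log(1/\varepsilon))$ such that, from any start, $X_r$ is within $\delta$ of $\pi$ and each vertex is missed up to time $r$ with probability at most $\delta$.

Let $W$ be the set missed by an independent stationary path of $r$ steps. Note that $\mathbb E\mu_{A\cap W}=(\mathbb E\mu_A)\mathsf K$ and $\mu\mathsf K=\mu$. Applying Lemma 5 to both inequalities in (3) gives
$$\Delta(A\cap W)\le\sqrt{\delta/\varepsilon}+2\sqrt\delta/\varepsilon\le\varepsilon/4.$$
Hence $\Delta(U_{t'}\cap W)\le\varepsilon/2$.

Now let $W'$ be the set missed by $X$ during $[t'+r,t'+2r]$. The law of $(U_{t'},W',X_{t'+3r})$ is within $2\delta$ of that of the independent triple $(U_{t'},W,Y)$ with $Y\sim\pi$. Since $U_{t'+3r}\subset U_{t'}\cap W'$, Lemma 4 gives
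$$d^\diamond(t'+3r)\le\varepsilon/2+2\delta\le\varepsilon.$$
As $1\le H\le t_{\rm cov}$, the window bound follows.

For graphs with $|V|\to\infty$, the lamplighter chain has mixing time of order $t_{\rm cov}$ and relaxation time of order $t_{\rm hit}$ [LPW, Theorems 19.1 and 19.2]. So $t_{\rm hit}=o(t_{\rm cov})$ implies cutoff. Conversely, cutoff for a reversible chain forces its relaxation time to be negligible compared with its mixing time [LPW, Proposition 18.4]. This proves Theorem 1. ∎

## 3. Potential theory on the torus

From now on we are in the setting of Theorem 2.

Let $|x|$ be the $\ell^\infty$ distance from $x$ to $0$ in $V$, and let $B(x,r)$ be the closed ball. Put $\hat x=(x_1,x_2)/n\in\mathbb T^2$. A set or tuple is *$\delta$-separated* if these projections are pairwise at distance at least $\delta$. We write $\operatorname{av}$ for a uniform average over $V$ or $V^k$, and $\operatorname{av}_B$ for an average over $B$. Inner products use counting measure.

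Let $X_t$ now be the stationary continuous-time walk with generator $\mathcal Lv(x)=\sum_{y\sim x}(v(y)-v(x))$. Its Dirichlet form is $\mathcal E(v)=-\langle v,\mathcal Lv\rangle$. With $p_t$ its heat kernel, let
$$G(x)=\int_0^\infty(p_t(x)-N^{-1})\,dt,\qquad g=G(0).$$
As a convolution operator, $G$ satisfies $-\mathcal LGv=v-\operatorname{av}v$. Since $\mathcal L=4d(P-I)$, the usual hitting time formula gives $t_*=4dNg$.

Fix a sequence $s_n\to s$, and put
$$\Lambda=\tfrac12\log N+s_n,\qquad p=e^{-\Lambda},\qquad u=g\Lambda.$$
Let $U$ be the set not visited by time $uN$. Our main task is to show that $\Delta(U)\to D_\gamma(s)$.

All estimates are for large $n$, with a threshold that may depend on every fixed parameter. In particular $\log n\le\Lambda\le d\log n$. In Sections 3 and 4, constants do not depend on $s$.

For $0\le r\le n$, define
$$w(r)=(1\vee(r\wedge h))^{d-2},\qquad G_r=\frac1{2\pi m}\log\frac n{r\vee h},\qquad\ell(r)=\log\frac nr .$$
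For $r\ge1$, a ball of radius $r$ has order $r^2w(r)$ points, and a sphere has $O(rw(r))$ points.

**Lemma 7.** For every $a\in(0,\infty]$:

(a) $G(x)=G_{|x|}+O(1/w(|x|))$, and $g=R_d+G_h+O(1/m)$.

(b) If $x\sim x'$, then $|G(x)-G(x')|\le C/((1+|x|)w(|x|))$.

(c) If $a<\infty$, then $2\pi mG(x)-\Gamma(\hat x)\to0$ uniformly on $|\hat x|\ge\delta$.

(d) If $x\ne0$, then $g-G(x)\ge1/(4d)$.

*Proof.* The heat kernel is a product of heat kernels on cycles. The standard one-dimensional bounds give, for $x\sim x'$ and $\rho=\sqrt{1+t}$,
$$p_t(x)+\rho|p_t(x)-p_t(x')|\le\frac{Ce^{-c|x|/\rho}}{\rho^2w(\rho)}\qquad(t\le n^2),$$
$$|p_t(x)-N^{-1}|+n|p_t(x)-p_t(x')|\le CN^{-1}e^{-ct/n^2}\qquad(t\ge n^2).$$
Integrating these proves (b).

Let $q_t$ be the heat kernel on $\mathbb Z_n^2$ and let $y=(x_1,x_2)$. For $t\ge h^2$ we have $p_t(x)=m^{-1}q_t(y)(1+O(e^{-ct/h^2}))$. Hence
$$G(x)=\int_0^{h^2}p_t(x)\,dt+\frac1m\int_{h^2}^\infty(q_t(y)-n^{-2})\,dt+O(1/m). \tag{4}$$
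The first integral is $O(1/w(|x|))$. At $x=0$ it equals $R_d+O(1/m)$, because for $t\le h^2$ the kernel $p_t(0)$ differs from its $\mathbb Z^d$ counterpart by $O(h^{-d})$.

For $1\le t\le n^2$, the local limit theorem gives
$$q_t(y)=(4\pi t)^{-1}+O\big((1+|y|^2)t^{-2}+n^{-2}\big).$$
The ranges $t\le|y|^2$ and $t\ge n^2$ contribute $O(1)$ to the second integral in (4). So that integral equals $mG_{|x|}+O(1)$, which proves (a).

In case (c), $h=O(\log n)$, and both the first integral and the error in (4) are $o(1/m)$. By the local limit theorem and dominated convergence, the second integral is $\Gamma(\hat x)/(2\pi)+o(1)$.

Finally, $2(g-G(x))$ is the effective resistance between $0$ and $x$, which is at least $1/(2d)$. ∎

Part (a) proves the formula for $t_*$ and shows that $g\asymp1$. Summing it over spheres gives, for $1\le r\le n$,
$$\operatorname{av}_{B(0,r)}|G-G_r|\le\frac C{w(r)},\qquad\operatorname{av}|G|\le\frac Cm,\qquad\operatorname{av}G^2\le\frac C{\log^2n}. \tag{5}$$
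It also gives $\Lambda/(\pi mg)\to\gamma^2$.

For $\epsilon\in(0,1)$ put $r_*=2d/\epsilon$. Then for $r_*\le r\le n$,
$$\frac\Lambda{w(r)}\le\epsilon\ell(r)+C,\qquad\Big|\frac{\Lambda G_r}g-\frac{\gamma^2}2\ell(r)\Big|\le\epsilon\ell(r). \tag{6}$$
Indeed, if $r\ge h\wedge\log n$, then $w(r)\ge c\log n$. Otherwise $w(r)\ge r_*$ and $\ell(r)\ge\frac12\log n$. This proves the first bound. For the second, $\ell(r\vee h)=(1+o(1))\ell(r)$ uniformly if $a<\infty$, while $\gamma=0$ if $a=\infty$.

A *flow* is an antisymmetric function $\theta$ on directed edges. Put $\operatorname{div}\theta(y)=\sum_{y'\sim y}\theta(y,y')$ and $\nabla v(y,y')=v(y)-v(y')$. Counting each edge once, we have $\langle\nabla v,\theta\rangle=\langle v,\operatorname{div}\theta\rangle$ and $\|\nabla v\|_2^2=\mathcal E(v)$.

**Lemma 8.** Let $4\le r\le n/10$ and $B=B(x,r)$. Let $\nu\le A/|B|$ be a probability measure on $B$. There is a flow $\theta$ inside $B$ with $\operatorname{div}\theta=\delta_x-\nu$ and
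$$|\theta(y,y')|\le\frac{C_A}{(1+|y-x|)\,w(|y-x|)},\qquad\|\theta\|_1\le C_Ar,\qquad\|\theta\|_2^2\le g-G_r+\frac{C_A}{w(r)}.$$

*Proof.* Take $x=0$. Let $\chi(y)=1\wedge(3-4|y|/r)_+$ and
$$\theta^0(y,y')=(\chi(y)\wedge\chi(y'))\,\nabla G(y,y').$$
By Lemma 7(b), $\theta^0$ satisfies the first two bounds, and $\operatorname{div}\theta^0=\delta_0+O(1/|B|)\mathbf 1_B$. By (5),
$$\|\theta^0\|_2^2\le\langle\nabla G,\theta^0\rangle=\langle G-G_r,\operatorname{div}\theta^0\rangle\le g-G_r+C/w(r).$$

The function $\delta_0-\nu-\operatorname{div}\theta^0$ is supported on the box $B$, sums to zero, and is $O_A(1/|B|)$. Average it along coordinate lines, one direction at a time. Each line has at most $2r+1$ points. So this function is the divergence of a flow $\theta^1$ in $B$ with $|\theta^1|\le C_A/(rw(r))$.

Both $\|\theta^1\|_2^2$ and $\|\theta^0\|_1\|\theta^1\|_\infty$ are $O_A(1/w(r))$. Take $\theta=\theta^0+\theta^1$. ∎

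## 4. A second moment bound inside the window

We use a truncated second moment, as in [MP, DDMP]. Our truncation is a *convex* constraint on the occupation measure. This reduces all the probability estimates to energy estimates.

Let $f_X(x)=u^{-1}\int_0^{uN}\mathbf 1_{\{X_t=x\}}dt$. It lies in the simplex $\Sigma=\{f\ge0:\operatorname{av}f=1\}$. The following is the non-asymptotic form of the Donsker–Varadhan upper bound (compare [W]).

**Lemma 9.** For every closed convex set $\mathcal C\subset\Sigma$,
$$\mathbb P(f_X\in\mathcal C)\le\exp\Big(-u\inf_{f\in\mathcal C}\mathcal E(\sqrt f)\Big).$$

*Proof.* The function $I(f)=\mathcal E(\sqrt f)$ is convex and continuous on $\Sigma$. Let $I^*(W)=\max_{f\in\Sigma}(\langle W,f\rangle-I(f))$. The top eigenvalue of $\mathcal L+W$ is $I^*(W)/N$. The Feynman–Kac formula therefore gives $\mathbb Ee^{u\langle W,f_X\rangle}\le e^{uI^*(W)}$. Apply Markov's inequality, and note that by the minimax theorem and convex duality,
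$$\sup_W\min_{f\in\mathcal C}\big(\langle W,f\rangle-I^*(W)\big)=\min_{\mathcal C}I.\qquad∎$$

The hypothesis $\gamma<2-\sqrt2$ gives $2\gamma-\gamma^2/2<1$. So we can fix $b\in(\gamma,0.6)$ with
$$2b-\gamma^2/2<1.$$
Below, $\epsilon$ in (6) is fixed small enough in terms of $a,b,d$. Constants that multiply $\epsilon$ do not depend on it.

Let $\mathcal R$ be the set of radii $2^{-i}n/20$, $i\ge0$, that are at least $r_*$. For $r\in\mathcal R$, take a maximal set of vertices at mutual distances greater than $r$. Let $\mathcal B_r$ be the family of balls of radius $r$ centred at these vertices. Every ball of radius $2r$ contains a member of $\mathcal B_r$, and $|\mathcal B_r|\le C(n/r)^2m/w(r)$.

For a constant $K>0$, put
$$z(r)=1-\frac{b\ell(r)+K}\Lambda,$$
which lies in $[1/3,1]$ for large $n$. Define the closed convex set
$$\mathcal C_K=\{f\in\Sigma:\ f\le9,\ \operatorname{av}_Bf\ge z(r)^2\text{ for all }r\in\mathcal R,\ B\in\mathcal B_r\},$$
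and let $\mathcal G_K=\{f_X\in\mathcal C_K\}$.

**Lemma 10.** For all large $K$, $\limsup_n\mathbb P(\mathcal G_K^c)\le Ce^{-K}$.

*Proof.* Write $v=\sqrt f$. For every $\zeta$ with sum zero, Cauchy–Schwarz gives
$$\langle\zeta,v\rangle^2\le\langle\zeta,G\zeta\rangle\,\mathcal E(v).$$
If $f(x)\ge9$, take $\zeta=\delta_x-N^{-1}$ to get $\mathcal E(v)\ge4/g$. By Lemma 9, $\mathbb P(\max f_X\ge9)\le Np^4\to0$.

Next fix $B\in\mathcal B_r$, and consider the convex set where $f\le9$ and $\operatorname{av}_Bf\le z(r)^2$. There $\operatorname{av}v\in[1/3,1]$. So the probability measure $\nu'=v/\sum v$ satisfies $\nu'\le9/N$ and $\langle\nu',v\rangle\ge1$. The uniform measure $\nu$ on $B$ satisfies $\langle\nu,v\rangle\le z(r)$.

For $\zeta=\nu'-\nu$, (5) gives $\langle\zeta,G\zeta\rangle\le G_r+C/w(r)$. With $\ell=\ell(r)$, (6) then yields
$$u\mathcal E(v)\ge\frac{(b\ell+K)^2}{(\gamma^2/2+C\epsilon)\ell+C}\ge\kappa\ell+K,\qquad\kappa=\frac{b^2}{\gamma^2/2+C\epsilon},$$
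provided $\kappa>1$ and $K$ is large.

If $a<\infty$, (6) gives $|\mathcal B_r|\le C(1+\ell)e^{2\ell}$, and $\kappa>2$ for small $\epsilon$. If $a=\infty$, then $|\mathcal B_r|\le Ce^{d\ell}$, and $\kappa>d$ for small $\epsilon$. In both cases, Lemma 9 and a union bound over $B$ and the dyadic radii finish the proof. ∎

List a nonempty set $S\subset V$ in *farthest-first order*, breaking ties by a fixed order on $V$. Thus $x_1$ is the first element of $S$, and $x_j$ maximises the distance to $\{x_1,\dots,x_{j-1}\}$. Call this distance $\rho_j$, and put $\rho_1=n$. The sequence $\rho_j$ is nonincreasing.

The *skeleton* of $S$ is $T=\{x_1,\dots,x_k\}$, where $k=k(S)$ is the last index with $\rho_k\ge40r_*$. Every point of $S$ is within $40r_*$ of $T$. So a given $T$ is the skeleton of at most $C^k$ sets. Put
$$\Pi(T)=\prod_{j\le k}(n/\rho_j)^2.$$

**Proposition 11.** There is $\beta\in(0,1)$ such that every $S$ with a $k$-point skeleton $T$ satisfies
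$$\mathbb P(S\subset U,\mathcal G_K)^2\le(C_Kp^2)^k\,\Pi(T)^\beta.$$

*Proof.* Let $f\in\mathcal C_K$ vanish on $S$, and put $v=\sqrt f$. We bound $\mathcal E(v)$ from below using one flow for each skeleton point.

Choose $r_j\in\mathcal R$ with $\rho_j/40<r_j\le\rho_j/20$. Choose $B_j\in\mathcal B_{r_j}$ inside $B(x_j,2r_j)$. Let $\nu_j$ be the probability measure proportional to $v\mathbf 1_{B_j}$. Since $v\le3$ and $\operatorname{av}_{B_j}v^2\ge1/9$, we have $\nu_j\le C/|B_j|$. Moreover,
$$\langle\nu_j,v\rangle=\frac{\operatorname{av}_{B_j}v^2}{\operatorname{av}_{B_j}v}\ge\big(\operatorname{av}_{B_j}v^2\big)^{1/2}\ge z(r_j).$$
Let $\theta_j$ be the flow from $x_j$ to $\nu_j$ in $B(x_j,2r_j)$ given by Lemma 8. Since $v(x_j)=0$, we have $\langle\nabla v,\theta_j\rangle\le-z(r_j)$.

These flows are nearly orthogonal. Fix $j$. For $i<j$, let $D_i=|x_i-x_j|\ge\rho_j$. The pointwise bound on $\theta_i$ and the $\ell^1$ bound on $\theta_j$ give
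$$|\langle\theta_i,\theta_j\rangle|\le\frac{Cr_j}{D_i\,w(r_j)}.$$
The inner product vanishes unless $D_i\le\rho_i$. For each $R$, the points $x_i$ with $R\le D_i<2R$ and $D_i\le\rho_i$ are at mutual distances at least $R$. There are therefore at most $C$ of them. Summing over $R=\rho_j,2\rho_j,4\rho_j,\dots$ gives
$$\sum_{i<j}|\langle\theta_i,\theta_j\rangle|\le C/w(r_j).$$

Expanding $\|\nabla v+g^{-1}\sum_j\theta_j\|_2^2\ge0$, we obtain
$$\mathcal E(v)\ge\sum_{j\le k}\Big[\frac{2z(r_j)}g-\frac{g-G_{r_j}+C/w(r_j)}{g^2}\Big].$$
Multiply by $u=g\Lambda$ and use (6):
$$u\mathcal E(v)\ge\sum_{j\le k}\big[\Lambda-\beta\ell(r_j)-2K-C\big],\qquad\beta=2b-\gamma^2/2+C\epsilon.$$
For small $\epsilon$ we have $\beta\in(0,1)$. Now apply Lemma 9 to $\{f\in\mathcal C_K:f|_S=0\}$. ∎

**Lemma 12.** For $0<\alpha<1$, the sum over all $k$-point skeletons satisfies
$$\sum_T\Pi(T)^\alpha\le(C_\alpha Nk^\alpha)^k/k!.$$

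*Proof.* Say that $x_j$ has level $i$ if $2^{-i-1}n<\rho_j\le2^{-i}n$. By the farthest-first rule, every point of level $i\ge1$ is within $2^{-i}n$ of a point of lower level. So, given the lower levels, the points of level $i$ lie in a set of at most $N\min(1,9k4^{-i})$ vertices.

Choose them as an unordered set, and sum over the sizes of the levels. The multinomial theorem gives
$$\sum_T\Pi(T)^\alpha\le\frac1{k!}\Big(N\sum_{i\ge0}4^{\alpha(i+1)}\min(1,9k4^{-i})\Big)^k.$$
The inner sum is $O_\alpha(k^\alpha)$. ∎

Since $Np^2=e^{-2s_n}$, we conclude that, simultaneously for all $k\ge1$,
$$\sum_{S:\,k(S)=k}\mathbb P(S\subset U,\mathcal G_K)^2\le\frac{(C_Ke^{-2s_n}k^\beta)^k}{k!}. \tag{7}$$
This is summable in $k$ for every $s$, because $\beta<1$.

## 5. Correlations and the scaling limit of $U$

For a real trigonometric polynomial $\psi$ on $\mathbb T^2$ with mean zero, put
$$W(x)=\frac{\psi(\hat x)}{gN},\qquad Y(\psi)=-\int_0^{uN}W(X_t)\,dt.$$
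For large $n$, $\sum_xW(x)=0$. Estimates in this section are uniform for $\psi$ in a bounded subset of a fixed finite-dimensional space. Constants may depend on that subset, on $\delta$, and on the number of points.

Define
$$J(\lambda)=2\sum_x\lambda(x)-\langle\lambda+W,G(\lambda+W)\rangle.$$
The next lemma uses the familiar eigenvalue approach to avoidance probabilities (see for example [BHT, Z]).

**Lemma 13.** Let $|S|$ be bounded, and let $\lambda$ be a bounded function supported on $S$. Then, uniformly,
$$\mathbb E\big[\mathbf 1_{\{S\subset U\}}e^{Y(\psi)}\big]\le e^{-uJ(\lambda)+o(1)}.$$
If $S$ is $\delta$-separated (or empty) and $\lambda=\mathbf 1_S/g$, equality holds.

*Proof.* Let $E_S$ be the minimum of $\mathcal E(v)+\langle W,v^2\rangle$ subject to $v|_S=0$ and $\operatorname{av}v^2=1$. Let $v\ge0$ be a minimiser, and put $\alpha=\operatorname{av}v$. By the Feynman–Kac formula and the spectral theorem, the expectation lies between $\alpha^2e^{-uE_S}$ and $e^{-uE_S}$.

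Since $|W|\le C/N$, testing with a multiple of $\mathbf 1_{V\setminus S}$ shows that $E_S=O(1)$. Off $S$ we have $-\mathcal Lv=(E_S/N-W)v$. On $S$ we have $\mathcal Lv\ge0$. As $\mathcal Lv$ sums to zero, it follows that $\|\mathcal Lv\|_1=O(1)$.

Put $\tilde v=v-\alpha=-G\mathcal Lv$. By (5), $1-\alpha^2=\operatorname{av}\tilde v^2=O(\log^{-2}n)$. Therefore
$$E_S=\mathcal E(\tilde v)+2\alpha\langle W,\tilde v\rangle+O(\log^{-2}n).$$
Expand $\mathcal E(\tilde v+\alpha G(\lambda+W))\ge0$ and use $\tilde v=-\alpha$ on $S$. This gives $E_S\ge\alpha^2J(\lambda)-O(\log^{-2}n)$. Since $J(\lambda)=O(1)$ and $u=O(\log n)$, the upper bound follows.

If $S$ is $\delta$-separated, the off-diagonal entries of $G$ on $S$ are $O(1/m)$. Also $\|GW\|_\infty=O(1/m)$ by (5). So there is $\lambda^*=\mathbf 1_S/g+O(1/m)$, supported on $S$, with $G(\lambda^*+W)=1$ on $S$. It is the critical point of the quadratic $J$ on $\mathbb R^S$. Hence $J(\lambda^*)=J(\mathbf 1_S/g)+O(m^{-2})$.

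The test function $v^*=1-G(\lambda^*+W)$ vanishes on $S$. By (5),
$$\operatorname{av}(v^*)^2=1+O(\log^{-2}n),\qquad\mathcal E(v^*)+\langle W,(v^*)^2\rangle=J(\lambda^*)+O(\log^{-2}n).$$
This gives the matching bound on $E_S$. ∎

We record three consequences. Put $\Gamma_n=2\Lambda G/g$. By Lemma 7, $\Gamma_n(x)-\gamma^2\Gamma(\hat x)\to0$ uniformly on $|\hat x|\ge\delta$. By (5), $\operatorname{av}\Gamma_n^2=O(1)$.

**Separated points.** Expand $J(\mathbf 1_S/g)$. Uniformly over $\delta$-separated $S=\{x_1,\dots,x_k\}$, with $k\ge0$,
$$p^{-k}\,\mathbb E\big[\mathbf 1_{\{S\subset U\}}e^{Y(\psi)}\big]=\exp\Big(\gamma^2\Big[\sum_{i<j}\Gamma(\hat x_i-\hat x_j)+\sum_i(\Gamma*\psi)(\hat x_i)+\frac12\int\psi\,(\Gamma*\psi)\Big]+o(1)\Big). \tag{8}$$

**One extra nearby point.** Let $T$ be $\delta$-separated with $|T|=k$. Let $y\notin T$ be within $40r_*$ of $T$. By Lemma 7(d), for fixed $\eta>0$,
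$$J(\mathbf 1_T/g+\eta\delta_y)\ge\frac kg+\frac\eta{2dg}-\eta^2g-o(1).$$
Taking $\eta$ small gives, uniformly,
$$\mathbb P(T\cup\{y\}\subset U)=o(p^k). \tag{9}$$

**Two separated tuples.** Let $\mathcal S\subset V^k$ be the set of $\delta$-separated tuples. For $\mathbf x,\mathbf y\in\mathcal S$, put
$$\varrho_n(\mathbf x,\mathbf y)=p^{-2k}\,\mathbb P(x_i,y_i\in U\text{ for all }i).$$
Let $\varrho=\exp(\gamma^2\sum\Gamma)$, where the sum is over all pairs among the $2k$ projected points. Take $\varrho=1$ if $\gamma=0$. For each $A$, the function $\varrho\wedge A$ is continuous on $(\mathbb T^2)^{2k}$. We claim that
$$\lim_{A\to\infty}\limsup_{n\to\infty}\ \operatorname{av}\big[\mathbf 1_{\mathcal S\times\mathcal S}\,|\varrho_n-\varrho\wedge A|\big]=0. \tag{10}$$
By (8), $\varrho_n\wedge A-\varrho\wedge A\to0$ in mean. So it suffices to bound the $3/2$-moment of $\varrho_n$ on $\mathcal S\times\mathcal S$.

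By (6) and $\gamma^2<1$, for small $\epsilon$ we have $\Gamma_n(x)\le\ell(|x|)+C$ whenever $|x|\ge r_*$. The pairs $(i,j)$ with $|\hat x_i-\hat y_j|<\delta/2$ form a partial matching. Delete each $y_j$ at distance less than $r_*$ from some $x_i$. Apply Lemma 13 with $\psi=0$ and $\lambda=1/g$ on the remaining points. This gives
$$\varrho_n\le C\prod_{(i,j)\text{ matched}}\omega(x_i-y_j),\qquad\omega(x)=\begin{cases}n/|x|,&|x|\ge r_*,\\1/p,&|x|<r_*.\end{cases}$$
We have $\operatorname{av}\omega^{3/2}=O(1)$, and the number of matchings is bounded. This proves (10).

We can now identify the scaling limit of $U$ by the usual $L^2$ method [B]. For planar walks, chaos limits of unvisited points appear in [AB, Z].

**Proposition 14.** Let $M^{(n)}(Q)=(Np)^{-1}\#\{x\in U:\hat x\in Q\}$. Jointly over finitely many dyadic squares, $M^{(n)}(Q)$ converges in law to $M_\gamma(Q)$.

*Proof.* Fix $j$ and put $\psi_z=F_j(\cdot-z)-1$. Define
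$$M^{(n,j)}(Q)=\int_Q\exp\Big(Y(\psi_z)-\tfrac{\gamma^2}2\mathbb E\Phi_j(z)^2\Big)dz.$$
By (8) with $k=0$, the coefficients of the trigonometric polynomial $z\mapsto Y(\psi_z)$ converge in law to those of $\gamma\Phi_j$. So $M^{(n,j)}$ converges in law to the $j$th approximation of $M_\gamma$.

Use (10) with $k=1$, and (8) with $k=1$ and $k=0$, to get
$$\lim_n\mathbb E\big(M^{(n)}(Q)-M^{(n,j)}(Q)\big)^2=\iint_{Q^2}\big(e^{\gamma^2\Gamma}-2e^{\gamma^2\Gamma*F_j}+e^{\gamma^2\Gamma*F_j*F_j}\big)(z-z')\,dz\,dz'.$$
By Jensen's inequality, the three exponentials are bounded in $L^2(\mathbb T^2)$ uniformly in $j$. They converge in measure to $e^{\gamma^2\Gamma}$ as $j\to\infty$. So the right side tends to zero. ∎

## 6. Proof of Theorem 2

Let $\mathcal Q_q$ be the partition of $\mathbb T^2$ into dyadic squares of side $2^{-q}$. Define the block sums
$$Z_Q=N^{-1/2}\sum_{x:\,\hat x\in Q}\sigma_x.$$
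Under $\mu$ they converge jointly in law to $\xi(Q)$.

Under $\mu_U$, the lamps in $U$ contribute $e^{-s_n}M^{(n)}(Q)$ to $Z_Q$. The other lamps are independent signs, and $|U|=o(N)$ in probability. So the conditional central limit theorem and Proposition 14 give
$$(Z_Q)_{Q\in\mathcal Q_q}\Longrightarrow\big(\xi(Q)+e^{-s}M_\gamma(Q)\big)_{Q\in\mathcal Q_q}\qquad\text{under }\mathbb E\mu_U. \tag{11}$$
The next proposition shows that these sums carry asymptotically all the information.

**Proposition 15.** For every $\eta>0$ there are $q'$ and polynomials $P_n$ in $(Z_Q)_{Q\in\mathcal Q_{q'}}$, with degrees and coefficients bounded uniformly in $n$, such that
$$\limsup_n\|L_U-P_n\|_{L^1(\mu)}\le\eta.$$

*Proof.* We make three approximations, each with arbitrarily small error.

*Step 1: truncation.* Replace $L_U$ by
$$\mathbb E\Big[\mathbf 1_{\mathcal G_K}\prod_{x\in U}(1+\sigma_x)\Big]=\sum_S\mathbb P(S\subset U,\mathcal G_K)\,\sigma_S.$$
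The $L^1$ error is $\mathbb P(\mathcal G_K^c)$, which is small for large $K$ by Lemma 10. Fix such a $K$. We measure the remaining errors in $L^2(\mu)$, where the $\sigma_S$ are orthonormal.

*Step 2: discarding sets.* By (7), we may discard all $S$ with $k(S)>k_0$, for a large fixed $k_0$.

Call a set or tuple *spread* if its projected points lie in squares of $\mathcal Q_q$ with pairwise disjoint closures. Spread sets are $2^{-q}$-separated. At most $Ck^24^{-q}N^k$ sets of size $k$ are not spread.

Fix $\alpha\in(\beta,1)$. By Proposition 11, Hölder's inequality and Lemma 12, the remaining sets whose skeleton is not spread have total squared coefficient at most
$$C_{K,k_0,s}\,4^{-q(1-\beta/\alpha)}.$$
Fix $q$ large and discard them.

There are $O(N^k)$ sets that have a spread $k$-point skeleton and differ from that skeleton. By (9), their total squared coefficient is $o(1)$. Discard these too.

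What remains is
$$\mathbb P(\mathcal G_K)+\sum_{k=1}^{k_0}\frac{p^k}{k!}\sum_{\mathbf x\in V^k}c_k(\mathbf x)\,\sigma_{x_1}\cdots\sigma_{x_k}, \tag{12}$$
where
$$c_k(\mathbf x)=p^{-k}\,\mathbb P(x_1,\dots,x_k\in U,\ \mathcal G_K)\,\mathbf 1_{\{\mathbf x\text{ spread}\}}.$$
By (8), $c_k$ is bounded uniformly in $n$.

*Step 3: averaging the coefficients.* For $q'\ge q$, let $\bar c_k$ be the average of $c_k$ over each product of $k$ blocks from $\mathcal Q_{q'}$. Put $\zeta=c_k-\bar c_k$. This function is bounded uniformly in $n$ and $q'$. It is supported on spread tuples and sums to zero on each product of blocks.

Set $\Xi=p^{-k}\operatorname{av}_{\mathbf x}\big[\zeta(\mathbf x)\mathbf 1_{\{x_1,\dots,x_k\in U\}}\big]$. Then
$$\operatorname{av}\zeta^2=\operatorname{av}(\zeta c_k)=\mathbb E[\mathbf 1_{\mathcal G_K}\Xi]\le(\mathbb E\Xi^2)^{1/2},$$
and
$$\mathbb E\Xi^2=\operatorname{av}_{\mathbf x,\mathbf y}\big[\zeta(\mathbf x)\zeta(\mathbf y)\varrho_n(\mathbf x,\mathbf y)\big].$$
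By (10), we may replace $\varrho_n$ by the continuous function $\varrho\wedge A$, with a small error that is uniform in $q'$. Because $\zeta$ has zero block sums, the resulting average is at most a constant times the oscillation of $\varrho\wedge A$ at scale $2^{-q'}$. Hence
$$\lim_{q'\to\infty}\limsup_n\operatorname{av}\zeta^2=0.$$

Replacing $c_k$ by $\bar c_k$ in (12) has squared $L^2$ cost $e^{-2ks_n}\operatorname{av}\zeta^2/k!$. The $k$th term then becomes
$$\frac{e^{-ks_n}}{k!}\sum_{Q_1,\dots,Q_k\in\mathcal Q_{q'}}\bar c_k(Q_1,\dots,Q_k)\,Z_{Q_1}\cdots Z_{Q_k},$$
which has the required form. ∎

**Convergence of $\Delta(U)$.** Let $\chi$ be a continuous $[0,1]$-valued function of finitely many block sums. By (11),
$$\int(L_U-1)\chi\,d\mu\longrightarrow\mathbb E\chi(\xi+e^{-s}M_\gamma)-\mathbb E\chi(\xi). \tag{13}$$
The supremum of the right side over all such $\chi$ is $D_\gamma(s)$. Hence $\liminf\Delta(U)\ge D_\gamma(s)$.

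For the reverse inequality, take $P_n$ from Proposition 15. Pass to a subsequence that realises $\limsup\Delta(U)$ and along which the coefficients of $P_n$ converge to those of a polynomial $P_\infty$. The block sums have bounded moments under $\mu$, so $\|L_U-P_\infty\|_1\le\eta+o(1)$.

Put $\chi=1\wedge(P_\infty-1)_+/\eta$. Then $(P_\infty-1)_+\le(P_\infty-1)\chi+\eta$. Therefore
$$\Delta(U)=\int(L_U-1)_+\,d\mu\le\int(L_U-1)\chi\,d\mu+3\eta+o(1)\le D_\gamma(s)+3\eta+o(1),$$
by (13). We have proved that
$$\Delta(U)\to D_\gamma(s)\quad\text{for every sequence }s_n\to s. \tag{14}$$

**Return to the lamplighter chain.** Let $t=\lfloor t_*(\frac12\log N+s)\rfloor$ and $\tau=\lceil t_*/\sqrt{\log n}\rceil$. Then $\tau=o(t_*)$, while $\tau/n^2\to\infty$ and $\tau/\sqrt t\to\infty$. The continuous-time walk is the lazy walk run at the jumps of a Poisson process of rate $4d$.

The lazy walk mixes in $O(n^2)$ steps. So, from any start, its path on $[\tau,t-\tau]$ together with its position at time $t$ is within $o(1)$ of a stationary path together with an independent uniform vertex. With probability $1-o(1)$, that path contains the continuous-time path up to time $(t-3\tau)/(4d)$. Lemma 4 and (14) give $\limsup d^\diamond(t)\le D_\gamma(s)$.

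Conversely, by convexity $d^\diamond(t)\ge\Delta(U_t)$ for a uniform start. With probability $1-o(1)$, $U_t$ contains the set missed by the continuous-time walk up to time $(t+\tau)/(4d)$. Lemma 4 and (14) give $\liminf d^\diamond(t)\ge D_\gamma(s)$.

**Properties of the profile.** The function $D_\gamma$ is nonincreasing because $d^\diamond$ is. It is continuous because (14) holds for every sequence $s_n\to s$.

Since $M_\gamma(\mathbb T^2)>0$ almost surely, testing the total mass shows that $D_\gamma(s)\to1$ as $s\to-\infty$. Finally, Lemma 10 and (7) give
$$D_\gamma(s)\le Ce^{-K}+\Big(\sum_{k\ge1}\frac{(C_Ke^{-2s}k^\beta)^k}{k!}\Big)^{1/2}.$$
Letting $s\to\infty$ and then $K\to\infty$ shows that $D_\gamma(s)\to0$. This completes the proof of Theorem 2. ∎

**Proof of Corollary 3.** For every $a>0$, Lemma 7(a) shows that effective resistances are bounded. The commute time identity gives $t_{\rm hit}=O(n^2\log n)$. Matthews' bound $t_{\rm cov}\le t_{\rm hit}(1+\log N)$ gives $t_{\rm cov}=O(n^2\log^2n)$. Theorem 1 now gives the first claim.

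If $\phi>1+\sqrt2$, the properties of $D_\gamma$ show that the window has order exactly $t_*$, and that $t^\diamond_{\rm mix}(\varepsilon)=t_*(\frac12\log N+O(1))$. It remains to substitute
$$t_*=\frac6\pi n^2\big((1+2\phi)\log n-\log\log n+O(1)\big),\qquad\tfrac12\log N=\log n+\tfrac12\log\log n+O(1).\qquad∎$$
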